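\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumitem}
\setlist{nosep}
\setlist[enumerate]{label={(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\title[Limit sets of Hilbert metric nonexpansive maps]{Limit sets of Hilbert metric
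nonexpansive maps: \\ the Karlsson--Nussbaum conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We consider the iterates of a map that is nonexpansive for Hilbert's projective metric
  on the interior of a cone in a normed space.
  We prove that the boundary points at which its orbits accumulate all lie on one
  supporting hyperplane.
  Nothing is assumed about the shape or the dimension of the cone.
  This settles the Karlsson--Nussbaum conjecture, both for bounded convex domains of $\R^N$
  and in the Banach space form stated by Nussbaum.
  The proof attaches to each accumulation point a dominion, that is, a region at infinity
  near which the orbit stays for arbitrarily long periods, and shows that these dominions
  cannot be disjoint.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the long-run behavior of maps that do not expand Hilbert's metric.
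On a bounded convex open set $\Omega \subset \R^N$, this metric is given by
\begin{equation}
  \label{eq:cross-ratio}
  d(x,y) = \log \frac{|x'-y| \, |y'-x|}{|x'-x| \, |y'-y|} ,
\end{equation}
where $x', y' \in \partial \Omega$ and the points $x', x, y, y'$ lie on a line in this order.
A map $f : \Omega \to \Omega$ is nonexpansive if
\[
  d(f(x),f(y)) \leq d(x,y) , \quad \forall x, y \in \Omega .
\]
Every order-preserving and homogeneous self-map of the interior of a cone induces such a map
on a section of the cone, and the fixed points then correspond to the eigenvectors.
For instance, the Shapley operator of a zero-sum stochastic game with finitely many states acts
in this way on a simplex, and the fixed points are the solutions of the ergodic equation of
the game.
When $f$ has no fixed point, its orbits tend to the boundary, and one would like to know
where they accumulate.

\medskip
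The model for this question is the Denjoy--Wolff theorem on holomorphic self-maps of the disc.
Beardon \cite{Bea97} showed that it remains true for Hilbert's metric if $\Omega$ is
strictly convex: all the orbits converge to the same boundary point.
This fails on other domains.
On a simplex, any convex subset of the boundary is contained in the limit set of an orbit of
some fixed point free nonexpansive map, as shown by Lins \cite{Lin07}.
For a general domain, Karlsson and Noskov \cite{KN02} found a boundary point that is joined
to every accumulation point by a segment contained in the boundary, and Nussbaum \cite{Nus07}
extended their result to cones in Banach spaces, under compactness assumptions on $f$.

Karlsson and Nussbaum conjectured the following stronger statement
(see \cite{Nus07}, \cite[Ch.~8]{LN12} and \cite{Kar14}):
\emph{if $f$ is nonexpansive and has no fixed point, then the accumulation points of its orbits
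are contained in one convex subset of the boundary.}
Nussbaum stated the conjecture in infinite dimension as well.
Lins proved it for polytopes \cite{Lin07}, and it also holds for planar domains
(see \cite{Lin07b}).
On a general domain it has been obtained under additional hypotheses on the dynamics.
It holds if the orbits escape at a linear rate, by an argument of Karlsson \cite{Kar01},
and if the distance between consecutive iterates tends to zero \cite{Nus07}.
Lemmens, Lins, Nussbaum and Wortel \cite{LLNW18}, who also extended a Wolff-type theorem of
Gaubert and Vigeral \cite{GV12}, proved it for order-preserving homogeneous maps whose orbits,
once rescaled by the spectral radius, are relatively compact or tend to infinity in norm.
To our knowledge, the general case has remained open in every dimension $N \geq 3$.

\medskip
Our aim is to prove the conjecture.
We show that, for any closed pointed cone with nonempty interior in a normed space,
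there is a supporting hyperplane that contains every boundary point at which some orbit
accumulates (Theorem~\ref{thm:main}).
No compactness is required, and it is enough that the iterates of $f$ increase distances
by at most a fixed additive constant.
For a bounded convex domain of $\R^N$, it follows that a nonexpansive map has no fixed point
if and only if some affine function, positive on the domain, tends to zero along all
the orbits (Theorem~\ref{thm:finite}).
We also prove the corresponding result for Thompson's metric (Theorem~\ref{thm:thompson}),
which was obtained in \cite{LLNW18} for maps with a relatively compact orbit.

The strategy has a parallel in the work of Hochart \cite{Hoc21} on the unique ergodicity of
zero-sum differential games (see also Akian, Gaubert and Hochart \cite{AGH20} for
eigenvectors in the positive orthant).
There, a dominion is a set near which the state can be kept, with any precision, for any
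length of time, and a uniquely ergodic game is shown to have no pair of disjoint dominions.
The reason is that a payoff which is small on one dominion and large on the other one
would have long-run averages that are too far apart.
We use this terminology, though none of the theorems of \cite{Hoc21}.
Our dominions lie at infinity, each accumulation point provides one of them, and
a counterexample to the conjecture would provide two that are disjoint.
What replaces ergodicity, and allows us to compare averages over two different dominions,
is an elementary inequality between oriented triangles and tripods (Lemma~\ref{lem:tripod}).

\medskip
The article has five more sections.
Section~\ref{sec:preliminaries} fixes the setting and lists standard facts on cones.
Section~\ref{sec:dominions} defines dominions and disposes of the orbits that escape
at a linear rate.
Section~\ref{sec:tripod} contains the tripod inequality and the proof of the main theorem.
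In Section~\ref{sec:finite} we specialize it to finite dimension, and in
Section~\ref{sec:thompson} we turn to Thompson's metric.

\section{Preliminaries}
\label{sec:preliminaries}

The material of this section is classical, and a detailed account can be found in
the monograph \cite{LN12}.

\subsection{Framework and standing assumption}

Let $V \neq \{0\}$ be a real normed space and let $K \subset V$ be a closed convex cone
with $K \cap (-K) = \{0\}$ and with nonempty interior $K^\circ$.
We write $v \leq w$ if $w - v \in K$, and we set
\[
  M(v/x) = \min \{ t \geq 0 \mid v \leq t x \} , \quad v \in V , \enspace x \in K^\circ .
\]
The function $M(\cdot/x)$ is finite, sublinear and order-preserving.
It vanishes on $-K$, it is positive on $K \setminus \{0\}$, and
\begin{equation}
  \label{eq:submultiplicative}
  M(v/x) \leq M(v/y) \, M(y/x) , \quad \forall v \in V , \enspace \forall x, y \in K^\circ .
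\end{equation}
For $x, y \in K^\circ$, the \emph{Funk function} and \emph{Hilbert's projective metric} are
\[
  F(x,y) = \log M(x/y) \qquad \text{and} \qquad d(x,y) = F(x,y) + F(y,x) .
\]
By \eqref{eq:submultiplicative}, both satisfy the triangle inequality.
For $\lambda, \mu > 0$ we have $F(\lambda x, \mu y) = F(x,y) + \log \lambda - \log \mu$,
so that $d(x,y)$ only depends on the rays through $x$ and $y$.

We fix a function $q : K^\circ \to (0,+\infty)$ that is positively homogeneous of degree one,
and we let $\Omega = \{ x \in K^\circ \mid q(x) = 1 \}$.
Then $d$ is a metric on $\Omega$.
A bounded convex open subset of $\R^N$ fits into this framework: we identify it with its copy
in $\R^N \times \{1\}$, we let $K$ be the closed cone that it generates, and we let $q$ be
the last coordinate.
In this case $d$ coincides with \eqref{eq:cross-ratio}, it induces the usual topology, and
its closed balls are compact and convex (see \cite[Ch.~2]{LN12}).

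The following hypothesis is in force until the end of Section~\ref{sec:finite}.

\begin{assumption}[Standing assumption]
  \label{asm:standing}
  The map $f : \Omega \to \Omega$ satisfies, for some constant $\kappa \geq 0$,
  \[
    d(f^k(x), f^k(y)) \leq d(x,y) + \kappa , \quad
    \forall x, y \in \Omega , \enspace \forall k \geq 0 .
  \]
\end{assumption}

Nonexpansive maps correspond to $\kappa = 0$.
We fix a base point $x_0 \in \Omega$ and we write $x_n = f^n(x_0)$ and $a_n = d(x_0,x_n)$.
Thus
\begin{equation}
  \label{eq:steps}
  d(x_n, x_{n+k}) \leq a_k + \kappa , \quad \forall n, k \geq 0 .
\end{equation}
The \emph{limit set} $\omega(x)$ of a point $x \in \Omega$ consists of the norm limits of
the convergent subsequences of $(f^n(x))_{n \geq 0}$.
The object of the article is the set
\[
  Z = \partial K \cap \bigcup_{x \in \Omega} \omega(x) .
\]
By Assumption~\ref{asm:standing}, for every $z \in Z$ there are points $w_j \in \Omega$ and
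integers $k_j$ such that
\begin{equation}
  \label{eq:approach}
  w_j \to z , \qquad k_j \to +\infty , \qquad \sup_j d(w_j, x_{k_j}) < +\infty .
\end{equation}
We then say that $(w_j,k_j)$ \emph{approaches} $z$.

\subsection{Normalized gauges}

With every $u \in K^\circ$ we associate the functions
\[
  \Phi_u(v) = \frac{M(v/u)}{M(x_0/u)} , \quad v \in V , \qquad \text{and} \qquad
  \Psi_u(x) = \frac{M(u/x)}{M(u/x_0)} , \quad x \in K^\circ .
\]
They split the normalized distance to $u$ into two terms:
\begin{equation}
  \label{eq:splitting}
  d(x,u) - d(x_0,u) = \log \Phi_u(x) + \log \Psi_u(x) , \quad \forall x \in K^\circ .
\end{equation}
This is the decomposition into a Funk part and a reverse Funk part with which
Walsh \cite{Wal08} described the horofunctions of a Hilbert geometry.

\begin{lemma}
  \label{lem:gauges}
  There is a constant $L > 0$ such that the following holds for all $u, u', x, y \in K^\circ$.
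  \begin{enumerate}
    \item \label{itm:lipschitz}
      The function $\Phi_u$ is sublinear, order-preserving and $L$-Lipschitz on $V$.
      Moreover, $\Phi_u(x_0) = 1$ and $0 \leq \Phi_u(v) \leq M(v/x_0) \leq L \norm{v}$
      for all $v \in V$.
    \item \label{itm:harnack}
      $\Phi_{u'} \leq e^{d(u,u')} \Phi_u$.
    \item \label{itm:comparison}
      $\Phi_u(x) \leq M(x/y) \Phi_u(y)$ and $\Psi_u(x) \leq M(y/x) \Psi_u(y)$.
      In particular, $\Psi_u(x) \geq 1/(L \norm{x})$.
    \item \label{itm:boundary}
      If a sequence $(w_j)$ in $K^\circ$ converges to $z \in \partial K$, then
      $M(x_0/w_j) \to +\infty$ and $\Phi_{w_j}(z) \to 0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Choose $L$ so that $K$ contains the closed ball of center $x_0$ and radius $1/L$.
  Then $v \leq L \norm{v} x_0$ for all $v \in V$.
  The inequalities in \ref{itm:lipschitz}, \ref{itm:harnack} and \ref{itm:comparison}
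  follow from this and from \eqref{eq:submultiplicative}, and a sublinear function
  bounded by $L \norm{\cdot}$ is $L$-Lipschitz.

  If $M(x_0/w_j)$ were bounded by $R$ along a subsequence, we would get $x_0 \leq R z$,
  hence $z \in K^\circ$.
  So $M(x_0/w_j) \to +\infty$, and
  \[
    \Phi_{w_j}(z) \leq \Phi_{w_j}(w_j) + L \norm{z - w_j}
    = \frac{1}{M(x_0/w_j)} + L \norm{z - w_j} \to 0 . \qedhere
  \]
\end{proof}

\section{Dominions of nonexpansive maps}
\label{sec:dominions}

In this section we introduce dominions and we explain how they control the convex hull of $Z$.

\subsection{Definition and characterization}

Given a nonempty finite set $J \subset K$ and $\eps > 0$, let
\[
  D_J^\eps = \{ u \in \Omega \mid \Phi_u(z) \leq \eps \text{ for all } z \in J \} .
\]
One may think of these sets as the neighborhoods of a region at infinity, namely the one
where the gauges vanish on $J$.
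Note that $D_J^\eps \cap D_{J'}^\eps = D_{J \cup J'}^\eps$.
The next definition is modeled on that of \cite{Hoc21}, with the choice of a starting time
in place of the choice of a strategy.

\begin{definition}[Dominions]
  The family $D_J = (D_J^\eps)_{\eps > 0}$ is a \emph{dominion} if
  \[
    \forall \eps > 0 , \quad \forall T \in \N , \quad \exists n \in \N , \quad
    \forall m \in \{0,\dots,T\} , \quad x_{n+m} \in D_J^\eps .
  \]
  Two dominions $D_J$ and $D_{J'}$ are \emph{disjoint} if $D_{J \cup J'}$ is not a dominion.
\end{definition}

\begin{lemma}
  \label{lem:characterization}
  The family $D_J$ is a dominion if and only if
  \begin{equation}
    \label{eq:characterization}
    \inf_{n \geq 0} \, \max_{z \in J} \Phi_{x_n}(z) = 0 .
  \end{equation}
  In that case, the convex cone generated by $J$ does not meet $K^\circ$.
\end{lemma}

\begin{proof}
  The condition is clearly necessary.
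  It is sufficient because, by \eqref{eq:steps} and Lemma~\ref{lem:gauges}\ref{itm:harnack},
  we have $\Phi_{x_{n+m}} \leq e^{a_m + \kappa} \Phi_{x_n}$, where the factor does not depend
  on $n$.
  If a nonnegative combination of elements of $J$ lies in $K^\circ$, then
  $x_0 \leq R \sum_{z \in J} z$ for some $R > 0$.
  This gives $1 \leq R \sum_{z \in J} \Phi_{x_n}(z)$ for all $n$,
  so that \eqref{eq:characterization} fails.
\end{proof}

\begin{lemma}
  \label{lem:singleton}
  For every $z \in Z$, the family $D_{\{z\}}$ is a dominion.
\end{lemma}

\begin{proof}
  Let $(w_j,k_j)$ approach $z$.
  By items \ref{itm:harnack} and \ref{itm:boundary} of Lemma~\ref{lem:gauges}, we have
  $\Phi_{x_{k_j}}(z) \leq e^{d(w_j, x_{k_j})} \Phi_{w_j}(z) \to 0$.
\end{proof}

\begin{example}
  Let $K$ be the positive orthant and let $x_0 = (1,\dots,1)$.
  Suppose that $f$ is induced by $\exp \circ \, S \circ \log$, where $S$ is the Shapley operator
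  of a zero-sum stochastic game.
  Up to an additive constant, $\log x_n$ is then the value of the game in $n$ stages.
  For $z \in K$ we have
  \[
    \Phi_u(z) = \max_i \, z_i \, \frac{\min_j u_j}{u_i} .
  \]
  Hence $D_J$ is a dominion if and only if, for suitable horizons, the value at every state
  in the support of an element of $J$ exceeds the minimal value by an arbitrarily large amount.
\end{example}

\subsection{Linear escape}

By Lemma~\ref{lem:characterization}, our task is to show that $D_J$ is a dominion for every
nonempty finite set $J \subset Z$.
When the orbits escape at a linear rate, this follows from Karlsson's record-time
argument \cite{Kar01}, which we recall.

\begin{lemma}
  \label{lem:linear}
  Suppose that $a_n / n$ does not tend to $0$.
  Then there are $\delta > 0$ and integers $r_i \to +\infty$ such that
  \begin{equation}
    \label{eq:records}
    d(x_k, x_{r_i}) - a_{r_i} \leq \kappa - \delta k ,
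    \quad \forall k \in \{0,\dots,r_i\} .
  \end{equation}
  Moreover, $\Phi_{x_{r_i}}(z) \to 0$ for every $z \in Z$.
\end{lemma}

\begin{proof}
  Take $\delta > 0$ such that $a_n - \delta n$ is not bounded above, and let $(r_i)$ be
  the times at which this sequence is larger than all its previous terms.
  For $k \leq r_i$, we get from \eqref{eq:steps} that
  $d(x_k,x_{r_i}) \leq a_{r_i - k} + \kappa \leq a_{r_i} - \delta k + \kappa$.

  Now let $(w_j,k_j)$ approach $z$.
  By \eqref{eq:splitting}, \eqref{eq:records} and Lemma~\ref{lem:gauges}, for every $j$,
  \[
    \limsup_{i \to \infty} \Phi_{x_{r_i}}(z) \leq L \norm{z - w_j}
    + L \norm{w_j} \exp \big( d(w_j,x_{k_j}) + \kappa - \delta k_j \big) .
  \]
  The right-hand side tends to $0$ as $j \to \infty$.
\end{proof}

\section{Limit sets via tripod approach}
\label{sec:tripod}

This section is devoted to the following statement, from which the main theorem will follow
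at once.

\begin{proposition}
  \label{prop:no-disjoint}
  For every nonempty finite set $J \subset Z$, the family $D_J$ is a dominion.
  In particular, no two of these dominions are disjoint.
\end{proposition}

The proof needs two lemmas, one on the geometry of the cone and one on long-run averages.

\subsection{Oriented triangles and tripods}

For $w_1, w_2, w_3 \in K^\circ$, we define the length of the oriented triangle with these
vertices by
\[
  \Gamma(w_1,w_2,w_3) = F(w_1,w_2) + F(w_2,w_3) + F(w_3,w_1) .
\]
It only depends on the rays through the three points.
By the triangle inequality for $F$, it is $1$-Lipschitz with respect to $d$ in each variable.

The lengths of the two orientations of a triangle add up to its perimeter for $d$, so
a nonexpansive map cannot increase their sum.
We now show that it can increase their maximum only by a universal constant.

\begin{lemma}[Tripod inequality]
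  \label{lem:tripod}
  Let $w_1, w_2, w_3 \in K^\circ$ and let $\Gamma^*$ be the larger of
  $\Gamma(w_1,w_2,w_3)$ and $\Gamma(w_3,w_2,w_1)$.
  Then
  \begin{equation}
    \label{eq:tripod}
    \Gamma^* \leq \inf_{p \in \Omega} \sum_{j=1}^3 d(w_j,p) \leq \Gamma^* + 3 \log 3 .
  \end{equation}
  Consequently, if the three points are in $\Omega$, then for all $k \geq 0$,
  \begin{equation}
    \label{eq:triangle-monotone}
    \Gamma \big( f^k(w_1), f^k(w_2), f^k(w_3) \big) \leq \Gamma^* + 3 \log 3 + 3 \kappa .
  \end{equation}
\end{lemma}

\begin{proof}
  The first inequality is obtained by adding the bounds
  $F(w_i,w_j) \leq F(w_i,p) + F(p,w_j)$ along the three sides of either oriented triangle.

  For the second one, write $F_{ij} = F(w_i,w_j)$.
  After exchanging $w_1$ and $w_3$ if necessary, we have
  \begin{equation}
    \label{eq:orientation}
    \Gamma^* = F_{12} + F_{23} + F_{31} \geq F_{32} + F_{13} + F_{21} .
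  \end{equation}
  We are free to multiply the points by positive scalars.
  We first rescale $w_3$ so that $F_{32} = F_{12}$.
  We then rescale $w_2$ so that $F_{23} = F_{13}$, which preserves the previous equality.
  Now \eqref{eq:orientation} reads $F_{31} \geq F_{21}$.
  Furthermore, the triangle inequalities
  \[
    F_{13} \leq F_{12} + F_{23} , \qquad F_{12} \leq F_{13} + F_{32} , \qquad
    F_{32} \leq F_{31} + F_{12}
  \]
  show respectively that $F_{12} \geq 0$, that $F_{23} = F_{13} \geq 0$ and that $F_{31} \geq 0$.
  Let $p = w_1 + w_2 + w_3$.
  Since $M(\cdot/w_j)$ is sublinear and $M(w_j/w_j) = 1$, we obtain
  \[
    M(p/w_1) \leq 3 e^{F_{31}} , \qquad M(p/w_2) \leq 3 e^{F_{12}} , \qquad
    M(p/w_3) \leq 3 e^{F_{23}} .
  \]
  We also have $M(w_j/p) \leq 1$ for every $j$.
  Therefore $\sum_j d(w_j,p) \leq \Gamma^* + 3 \log 3$, and the same bound holds for
  the point $p / q(p)$ of $\Omega$.

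  Finally, for every $p \in \Omega$, the left-hand side of \eqref{eq:triangle-monotone} is
  at most $\sum_j d(f^k(w_j), f^k(p))$, hence at most $\sum_j d(w_j,p) + 3 \kappa$.
  It remains to take the infimum over $p$.
\end{proof}

\begin{remark}
  The rescaling in this proof is the three-point case of linear programming duality for
  the optimal assignment problem.
  On a simplex, the minimization in \eqref{eq:tripod} is an instance of the tropical
  Fermat--Weber problem studied by Lin and Yoshida \cite{LY18}.
\end{remark}

\subsection{Long-run averages}

We shall average over long time intervals by means of a generalized limit, as is customary
in metric fixed point theory.
Fix a nonprincipal ultrafilter $\U$ on the positive integers.
For a bounded array of real numbers $(\xi_{i,m})_{i \geq 1, m \geq 0}$, let
\[
  \E[\xi_{i,m}] = \lim_{i \to \U} \, \frac{1}{i} \sum_{m=0}^{i-1} \xi_{i,m} .
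\]
The functional $\E$ is linear and order-preserving, it preserves constants, and it only
involves the entries with $m < i$.

\begin{lemma}
  \label{lem:averages}
  Let $k \geq 0$ be an integer.
  \begin{enumerate}
    \item If $(\xi_{i,m})$ is bounded, then $\E[\xi_{i,m+k}] = \E[\xi_{i,m}]$.
    \item Suppose that $a_n / n \to 0$, and let $(\beta_{i,m})$ be a possibly unbounded array
      such that $|\beta_{i,m+l} - \beta_{i,m}| \leq 2 (a_l + \kappa)$ for all $i, m, l$.
      Then $\E[\beta_{i,m+k} - \beta_{i,m}] = 0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Every array satisfies
  \[
    \sum_{m=0}^{i-1} (\xi_{i,m+k} - \xi_{i,m}) = \sum_{m=0}^{k-1} (\xi_{i,m+i} - \xi_{i,m}) .
  \]
  In both cases, the right-hand side is $o(i)$.
\end{proof}

\subsection{Absence of disjoint dominions}

We have all we need to prove the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:no-disjoint}]
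  By Lemmas~\ref{lem:characterization} and~\ref{lem:linear}, we may assume that $a_n / n \to 0$.
  We argue by contradiction and we take a nonempty finite set $J \subset Z$ of minimal
  cardinality such that $D_J$ is not a dominion.
  Then
  \[
    c = \inf_{n \geq 0} \, \max_{z \in J} \Phi_{x_n}(z) > 0 .
  \]
  By Lemma~\ref{lem:singleton}, the set $J$ contains two distinct points $z_1$ and $z_2$.
  By minimality, $D_{J \setminus \{z_2\}}$ and $D_{J \setminus \{z_1\}}$ are dominions,
  and they are disjoint.

  \medskip
  \emph{Step 1: long stays in the two dominions.}
  Let $\eps_i = c / (i+1)$.
  We claim that, after exchanging $z_1$ and $z_2$ if necessary, there are a constant $R \geq 0$
  and integers $n_i, n_i' \geq 0$ such that the points
  \[
    u_{i,m} = x_{n_i + m} , \qquad v_{i,m} = x_{n_i' + m} , \qquad i \geq 1 , \enspace m \geq 0 ,
  \]
  satisfy, whenever $m \leq i$,
  \begin{gather}
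    \label{eq:stay-1}
    \Phi_{u_{i,m}}(z_1) \leq \eps_i , \qquad \Phi_{u_{i,m}}(z_2) \geq c , \\
    \label{eq:stay-2}
    \Phi_{v_{i,m}}(z_2) \leq \eps_i , \qquad \Phi_{v_{i,m}}(z_1) \geq c , \\
    \label{eq:stay-3}
    \theta_{i,m} := \Gamma(v_{i,m}, x_0, u_{i,m}) - \Gamma(u_{i,m}, x_0, v_{i,m}) \leq R .
  \end{gather}

  To see this, choose $n_i$ and $n_i'$ so that $u_{i,m} \in D^{\eps_i}_{J \setminus \{z_2\}}$
  and $v_{i,m} \in D^{\eps_i}_{J \setminus \{z_1\}}$ for all $m \leq 2i$.
  Since $\eps_i < c$, the definition of $c$ shows that \eqref{eq:stay-1} and \eqref{eq:stay-2}
  hold for all $m \leq 2i$.
  If the numbers $\theta_{i,m}$ with $m \leq i$ are bounded above, the claim is proved.

  Otherwise, for every $T \geq 1$ there are $i \geq T$ and $m \leq i$ such that
  $\theta_{i,m} \geq 4 \max_{l \leq T} (a_l + \kappa)$.
  The Lipschitz property of $\Gamma$ and \eqref{eq:steps} give
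  $|\theta_{i,m+l} - \theta_{i,m}| \leq 4 (a_l + \kappa)$, so that $\theta_{i,m+l} \geq 0$
  for $0 \leq l \leq T$.
  Note also that $m + T \leq 2i$ and $\eps_i \leq \eps_T$.
  We now exchange $z_1$ and $z_2$, and we take $(n_i' + m, n_i + m)$ as the new pair of
  starting times with index $T$.
  Exchanging the two sequences of points changes the sign of $\theta$, so the claim holds
  with $R = 0$.

  \medskip
  \emph{Step 2: two averages.}
  For $x \in \Omega$, let
  \begin{align*}
    H(x) & = \E \big[ \log \Phi_{u_{i,m}}(x) + \log \Psi_{u_{i,m}}(x) \big] , \\
    G(x) & = \E \big[ \log \Phi_{v_{i,m}}(x) + \log \Psi_{u_{i,m}}(x) \big] .
  \end{align*}
  By Lemma~\ref{lem:gauges}\ref{itm:comparison}, each of these logarithms is a bounded array
  when $x$ is fixed, and the functions $H$ and $G$ are $1$-Lipschitz with respect to $d$.
  The difference $H(x) - G(x)$ compares the averages of the ``payoff''
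  $u \mapsto \log \Phi_u(x)$ over the two dominions.

  \medskip
  \emph{Step 3: $H$ is bounded below along the orbit.}
  Let $\beta_{i,m} = d(x_0, u_{i,m})$.
  Since $u_{i,m+k} = f^k(u_{i,m})$, we have for all $n, k \geq 0$,
  \[
    d(x_{n+k}, u_{i,m+k}) - \beta_{i,m+k} \leq
    d(x_n, u_{i,m}) - \beta_{i,m} + \kappa - (\beta_{i,m+k} - \beta_{i,m}) .
  \]
  By \eqref{eq:steps}, the array $(\beta_{i,m})$ satisfies the hypothesis of
  Lemma~\ref{lem:averages}.
  Applying $\E$ and using \eqref{eq:splitting}, we get
  \begin{equation}
    \label{eq:H-monotone}
    H(x_{n+k}) \leq H(x_n) + \kappa .
  \end{equation}
  Let $(w_j,k_j)$ approach $z_2$.
  If $j$ is large enough, then \eqref{eq:stay-1} and Lemma~\ref{lem:gauges}\ref{itm:lipschitz}
  give $\Phi_{u_{i,m}}(w_j) \geq c/2$ for all $m \leq i$.
  Together with Lemma~\ref{lem:gauges}\ref{itm:comparison}, this yields
  \[
    H(w_j) \geq \log (c/2) - \log (L \norm{w_j}) .
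  \]
  So the sequence $H(w_j)$ is bounded below, and by \eqref{eq:approach} the same is true of
  $H(x_{k_j})$.
  Since $k_j \to +\infty$, it follows from \eqref{eq:H-monotone} that
  $\inf_n H(x_n) > -\infty$.

  \medskip
  \emph{Step 4: $G$ is bounded above along the orbit.}
  For all $u, v, x \in \Omega$, the definition of $\Gamma$ gives
  \[
    \Gamma(u,x,v) - \Gamma(u,x_0,v) = \log \Phi_v(x) + \log \Psi_u(x) .
  \]
  Let $\gamma_{i,m} = \Gamma(u_{i,m}, x_0, v_{i,m})$ and $R' = R + 3 \log 3 + 3 \kappa$.
  For $m \leq i$ and $k \geq 0$, we deduce from \eqref{eq:triangle-monotone}
  and \eqref{eq:stay-3} that $\Gamma(u_{i,m+k}, x_k, v_{i,m+k}) \leq \gamma_{i,m} + R'$,
  that is,
  \[
    \log \Phi_{v_{i,m+k}}(x_k) + \log \Psi_{u_{i,m+k}}(x_k)
    \leq R' - (\gamma_{i,m+k} - \gamma_{i,m}) .
  \]
  By \eqref{eq:steps} and the Lipschitz property of $\Gamma$, the array $(\gamma_{i,m})$
  satisfies the hypothesis of Lemma~\ref{lem:averages}.
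  Applying $\E$, we obtain $G(x_k) \leq R'$ for all $k$.

  \medskip
  \emph{Step 5: conclusion.}
  This time, let $(w_j,k_j)$ approach $z_1$.
  By Steps~3 and~4, the function $H - G$ is bounded below along the orbit of $x_0$.
  It is Lipschitz with respect to $d$, so it is also bounded below along $(w_j)$.
  On the other hand, for $j$ large enough and $m \leq i$, \eqref{eq:stay-1} and
  \eqref{eq:stay-2} give
  \[
    \Phi_{u_{i,m}}(w_j) \leq \eps_i + L \norm{w_j - z_1} \qquad \text{and} \qquad
    \Phi_{v_{i,m}}(w_j) \geq c/2 .
  \]
  Since $\eps_i \to 0$, it follows that
  \[
    H(w_j) - G(w_j) \leq \log \big( L \norm{w_j - z_1} \big) - \log (c/2) .
  \]
  The right-hand side tends to $-\infty$, which is the desired contradiction.
\end{proof}

We arrive at the main result of the article.

\begin{theorem}
  \label{thm:main}
  Under Assumption~\ref{asm:standing}, there is a continuous linear form $\phi$ on $V$
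  that is positive on $K^\circ$ and vanishes on $Z$.
  In particular, the closed convex hull of $Z$ is contained in $\partial K$.
\end{theorem}

\begin{proof}
  Let $C$ be the convex cone generated by $Z \cup \{0\}$.
  By Proposition~\ref{prop:no-disjoint} and Lemma~\ref{lem:characterization}, it does not meet
  the open convex cone $K^\circ$.
  The Hahn--Banach theorem provides a continuous linear form $\phi$ that is positive
  on $K^\circ$ and nonpositive on $C$.
  As $K$ is the closure of $K^\circ$, the form $\phi$ is nonnegative on $K$, and so it vanishes
  on $C$.
  Thus $Z$ is contained in $K \cap \ker \phi$, which is a closed convex subset of $\partial K$.
\end{proof}

\begin{corollary}
  \label{cor:banach}
  If $x \in \Omega$ satisfies $\omega(x) \subset \partial K$, then the closed convex hull of
  $\omega(x)$ is contained in $\partial K$.
  \qed
\end{corollary}

In \cite{Nus07}, Nussbaum considers fixed point free nonexpansive maps on a normal cone in
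a Banach space.
He proves under compactness assumptions that $\omega(x) \subset \partial K$, and he conjectures
that the convex hull of $\omega(x)$ is then contained in $\partial K$.
This is the content of Corollary~\ref{cor:banach}.
In the absence of compactness, an orbit may have accumulation points both in $K^\circ$ and
in $\partial K$, so that the former have to be left out of $Z$.
The next example, in the spirit of Stachura \cite{Sta85}, illustrates this.

\begin{example}
  Let $V = \R \times \ell^2 \times \R$ and
  $K = \{ (s,\xi,t) \mid s, t \geq 0 , \ st \geq \norm{\xi}^2 \}$, with $q(s,\xi,t) = s + t$.
  Given a surjective affine isometry $A \xi = U \xi + b$ of $\ell^2$, the linear map
  \[
    (s,\xi,t) \mapsto
    \big( s + 2 \langle U \xi, b \rangle + t \norm{b}^2 , \ U \xi + t b , \ t \big)
  \]
  preserves $t$ and $st - \norm{\xi}^2$.
  It is therefore an automorphism of $K$, and it induces an isometry $f$ of $\Omega$.
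  The orbit of $x_0 = (\frac12, 0, \frac12)$ is
  \[
    x_n = \frac{(1 + \norm{\xi_n}^2, \ \xi_n, \ 1)}{2 + \norm{\xi_n}^2} ,
    \qquad \xi_n = A^n(0) .
  \]
  Edelstein \cite{Ede64} constructed such an isometry $A$ for which $(\xi_n)$ is unbounded and
  has a subsequence converging to $0$.
  In that case, $\omega(x_0)$ contains both the interior point $x_0$ and the boundary
  point $(1,0,0)$.
\end{example}

\section{Denjoy--Wolff theorem in finite dimension}
\label{sec:finite}

Throughout this section, $\Omega$ is a bounded convex open subset of $\R^N$.
Here the situation of the last example cannot occur, and Theorem~\ref{thm:main} takes
the following form.

\begin{theorem}
  \label{thm:finite}
  Under Assumption~\ref{asm:standing}, the following assertions are equivalent:
  \begin{enumerate}
    \item \label{itm:unbounded}
      one (hence every) orbit of $f$ is unbounded for Hilbert's metric;
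    \item \label{itm:functional}
      there is an affine function $\phi$, positive on $\Omega$, such that $\phi \circ f^n \to 0$
      uniformly on the compact subsets of $\Omega$.
  \end{enumerate}
  If $f$ is nonexpansive, they are also equivalent to:
  \begin{enumerate}[resume]
    \item \label{itm:no-fixed-point}
      $f$ has no fixed point.
  \end{enumerate}
  When they hold, all the limit sets are contained in the convex subset
  $\{ x \in \overline{\Omega} \mid \phi(x) = 0 \}$ of $\partial \Omega$.
\end{theorem}

The proof uses the fact that an unbounded orbit eventually leaves every bounded set.
We establish it right afterward, in Lemma~\ref{lem:calka}.

\begin{proof}
  Assume \ref{itm:unbounded}.
  By Lemma~\ref{lem:calka} we have $a_n \to +\infty$, so that $\omega(x_0) \subset Z$.
  Let $\phi$ be given by Theorem~\ref{thm:main}.
  It vanishes on $\omega(x_0)$ and $\overline{\Omega}$ is compact, hence $\phi(x_n) \to 0$.
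  Since $q$ is linear, we have $M(y/x) \geq 1$, and thus $x \leq e^{d(x,y)} y$,
  for all $x, y \in \Omega$.
  Consequently,
  \[
    0 < \phi(f^n(x)) \leq e^{d(x,x_0) + \kappa} \, \phi(x_n) , \quad \forall x \in \Omega ,
  \]
  which proves \ref{itm:functional}.
  Conversely, a bounded orbit lies in a compact subset of $\Omega$, on which $\phi$ has
  a positive minimum.
  So \ref{itm:functional} implies \ref{itm:unbounded}.

  The equivalence of \ref{itm:unbounded} and \ref{itm:no-fixed-point} is classical
  (see \cite[Ch.~3]{LN12}), and we recall the argument.
  A fixed point is a bounded orbit.
  In the other direction, suppose that $f$ is nonexpansive and that $r = \sup_n a_n$ is finite.
  The set $\{ x \in \Omega \mid \limsup_n d(x,x_n) \leq r \}$ is nonempty, compact and convex,
  and $f$ maps it into itself.
  By Brouwer's theorem, it contains a fixed point.
\end{proof}

For nonexpansive maps, the remaining lemma is a theorem of Ca{\l}ka \cite{Cal84}.
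We check that the usual covering argument tolerates the constant $\kappa$.

\begin{lemma}
  \label{lem:calka}
  The sequence $(a_n)$ either is bounded or tends to $+\infty$.
\end{lemma}

\begin{proof}
  Suppose that $a_j \leq r$ for infinitely many $j$, and let
  $I = \{ n \mid a_n \leq r + 1 + \kappa \}$.
  Closed balls being compact, there is a finite set $I_0 \subset I$ such that for every
  $n \in I$ we can find $m \in I_0$ with $d(x_n,x_m) \leq 1$.
  Fix $j > \max I_0$ with $a_j \leq r$.
  For such $n$ and $m$ we have $d(x_{n+j-m}, x_j) \leq 1 + \kappa$, hence $n + j - m \in I$.
  Since $0 \in I$ and $1 \leq j - m \leq j$, every nonnegative integer is of the form $n + k$
  with $n \in I$ and $0 \leq k \leq j$.
  By \eqref{eq:steps}, the sequence $(a_n)$ is bounded by
  $r + 1 + 2 \kappa + \max_{k \leq j} a_k$.
\end{proof}

In terms of nonlinear eigenvectors, Theorem~\ref{thm:finite} gives the following alternative.

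\begin{corollary}
  Let $K$ be finite-dimensional and let $T : K^\circ \to K^\circ$ be order-preserving and
  positively homogeneous of degree one.
  Either $T$ has an eigenvector in $K^\circ$, or there is a linear form $\phi$, positive
  on $K^\circ$, such that $\phi(T^n(x)) / \norm{T^n(x)} \to 0$ for all $x \in K^\circ$.
\end{corollary}

\begin{proof}
  Take for $q$ a linear form that is positive on $K \setminus \{0\}$.
  Then $\Omega$ is bounded, and $q$ is comparable to the norm on $K$.
  Since $M(T(x)/T(y)) \leq M(x/y)$, the map $x \mapsto T(x) / q(T(x))$ is nonexpansive
  on $\Omega$.
  Its fixed points are the eigenvectors of $T$ in $\Omega$, and Theorem~\ref{thm:finite} applies.
\end{proof}

\begin{example}
  Let $K$ be the cone of positive semidefinite symmetric matrices.
  Then $\phi(X) = \operatorname{tr}(BX)$ for some nonzero $B \in K$, and $B$ dominates
  $\xi \xi^\intercal$ for some vector $\xi \neq 0$.
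  So, if $T$ has no positive definite eigenvector, then the same vector $\xi$ lies in the kernel
  of every accumulation point of $T^n(X) / \operatorname{tr} T^n(X)$, whatever
  the positive definite initial matrix $X$.
\end{example}

\begin{remark}[Continuous time]
  Let $(f_t)_{t \geq 0}$ be a semigroup of nonexpansive self-maps of $\Omega$ with continuous
  trajectories.
  The distance between $f_t(x)$ and $f_{\lfloor t \rfloor}(x)$ is at most
  $\max_{s \leq 1} d(f_s(x),x)$.
  Hence, if one trajectory is unbounded, Theorem~\ref{thm:finite} applies to $f_1$, and
  the function $\phi$ that it provides satisfies $\phi(f_t(x)) \to 0$ as $t \to +\infty$,
  for all $x \in \Omega$.
\end{remark}

\section{Limit sets for Thompson's metric}
\label{sec:thompson}

To close the article, we return to a cone in an arbitrary normed space and we equip $K^\circ$
with \emph{Thompson's metric},
\[
  d_T(x,y) = \max \{ F(x,y), F(y,x) \} .
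\]
The distance from a fixed element of $K^\circ$ to points that converge to the boundary
is eventually given by the Funk part alone.
For this reason tripods are not needed, and the conclusion is stronger.

\begin{theorem}
  \label{thm:thompson}
  Let $g : K^\circ \to K^\circ$ satisfy $d_T(g^k(x), g^k(y)) \leq d_T(x,y) + \kappa$ for all
  $x, y \in K^\circ$ and $k \geq 0$.
  Suppose that some orbit of $g$ has an accumulation point in $\partial K$.
  Then there is a continuous linear form $\phi$, positive on $K^\circ$, such that
  $\phi(g^n(x)) \to 0$ for all $x \in K^\circ$.
\end{theorem}

\begin{proof}
  We take the initial point of this orbit as base point $x_0$, and we now write
  $x_n = g^n(x_0)$ and $a_n = d_T(x_0,x_n)$.
  The estimate \eqref{eq:steps} holds with $d_T$ in place of $d$.
  Let $x_{n_i} \to z \in \partial K$, with $n_i \to +\infty$.

  It suffices to find a sublinear, order-preserving and Lipschitz function $\Phi$ on $V$ such that
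  $\Phi(x_0) = 1$ and $\Phi(x_n) \to 0$.
  Indeed, the Hahn--Banach theorem then gives a linear form $\phi \leq \Phi$ with $\phi(x_0) = 1$.
  It is continuous, and it is nonnegative on $K$ because $\Phi \leq 0$ on $-K$.
  Hence it is positive on $K^\circ$, and
  $\phi(g^n(x)) \leq e^{d_T(x,x_0) + \kappa} \Phi(x_n) \to 0$.
  We shall obtain $\Phi$ from the gauges $\Phi_u$ by pointwise limits along $\U$, so that
  only the convergence $\Phi(x_n) \to 0$ has to be checked.

  Assume first that $a_n / n$ does not tend to $0$.
  The proof of \eqref{eq:records} applies to $d_T$, and it provides $\delta > 0$ and
  times $r_i$.
  If we had $a_{r_i} = F(x_{r_i}, x_0)$ for infinitely many $i$, then the inequality
  $F(x_{r_i},x_0) \leq d_T(x_k,x_{r_i}) + F(x_k,x_0)$ would give
  $F(x_k,x_0) \geq \delta k - \kappa$ for all $k$.
  This is impossible since $(x_{n_i})$ is bounded in norm.
  So $a_{r_i} = F(x_0,x_{r_i})$ for large $i$, and \eqref{eq:records} shows that
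  $\Phi = \lim_{i \to \U} \Phi_{x_{r_i}}$ satisfies $\Phi(x_k) \leq e^{\kappa - \delta k}$
  for all $k$.

  Assume now that $a_n / n \to 0$.
  For $m \in \Z$, let
  \[
    \Phi^m = \lim_{i \to \U} \Phi_{x_{n_i + m}} \qquad \text{and} \qquad
    b_m = \lim_{i \to \U} \, (a_{n_i + m} - a_{n_i}) .
  \]
  We have $d_T(x_{n_i+m}, x_{n_i}) \leq a_{|m|} + \kappa$, so $|b_m| \leq a_{|m|} + \kappa$.
  Since $d \leq 2 d_T$, items \ref{itm:harnack} and \ref{itm:boundary} of Lemma~\ref{lem:gauges}
  give $\Phi^m(z) = 0$.
  For fixed $m$ and $x \in K^\circ$, the sequence $F(x_{n_i+m}, x)$ is bounded above,
  whereas $F(x, x_{n_i+m}) \to +\infty$ by Lemma~\ref{lem:gauges}\ref{itm:boundary}.
  Hence $d_T(x, x_{n_i+m}) = F(x, x_{n_i+m})$ for large $i$, and
  \[
    \lim_{i \to \U} \big( d_T(x, x_{n_i+m}) - a_{n_i} \big) = \log \Phi^m(x) + b_m .
  \]
  Passing to the limit in $d_T(x_{j+k}, x_{n_i+m}) \leq d_T(x_j, x_{n_i+m-k}) + \kappa$,
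  we obtain, for all $j, k \geq 0$ and $m \in \Z$,
  \[
    \Phi^m(x_{j+k}) \leq e^{\kappa + b_{m-k} - b_m} \, \Phi^{m-k}(x_j)
    \leq e^{\kappa + b_{m-k} - b_m} L \norm{x_j - z} .
  \]
  We remove the term $b_{m-k} - b_m$ by a vanishing discount.
  For every $l \geq 1$, the function $m \mapsto b_m - |m| / l$ attains its maximum over $\Z$
  at some $m_l$, and then $b_{m_l - k} - b_{m_l} \leq k / l$.
  Thus $\Phi = \lim_{l \to \U} \Phi^{m_l}$ satisfies
  $\Phi(x_{j+k}) \leq e^\kappa L \norm{x_j - z}$ for all $j, k \geq 0$.
  Choosing $j = n_i$ with $i$ large, we conclude that $\Phi(x_n) \to 0$.
\end{proof}

\begin{remark}
  In finite dimension, the closed balls of $d_T$ are compact and convex, so that
  Lemma~\ref{lem:calka} and the fixed point argument of Theorem~\ref{thm:finite} apply
  without change.
  Thus, if $g$ is nonexpansive for $d_T$ and has no fixed point, then either all its orbits
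  tend to infinity in norm, or some linear form, positive on $K^\circ$, tends to zero along
  all of them.
\end{remark}

\end{document}
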